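\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\tht}{\theta}
\newcommand{\La}{\Lambda}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\jet}[1]{\langle #1\rangle}

\title[Lyapunov exponents for smooth quasi-periodic potentials]
{Sharp conditions for uniform positivity of the Lyapunov exponent of smooth quasi-periodic Schr\"odinger cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f:\T\to\R$ be of class $C^m$ and take each value at most $m$ times, counted with multiplicity. Let $\om$ satisfy $\beta(\om)<\infty$. We consider the Schr\"odinger cocycle with potential $\la f$ and frequency $\om$, and obtain three results.

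(1) For large $\la$ the Lyapunov exponent equals $\int_\T\log|\la f-E|\,d\tht+O(\la^{-c})$, uniformly in $E\in\R$. This applies to every $C^\infty$ Morse function, whatever the number of critical points.

(2) The regularity is optimal. For a generic $C^s$ function which takes some value more than $s$ times, no positive lower bound holds for all $E$ and all large $\la$.

(3) The arithmetic condition is optimal. If $\beta(\om)=\infty$, the exponent vanishes at the bottom of the spectrum for a generic $C^\infty$ potential.
\end{abstract}
\maketitle

\section{Introduction}

Let $\T=\R/\Z$, let $\om$ be irrational, and let $f:\T\to\R$ be continuous. We study the cocycle $(\tht,x)\mapsto(\tht+\om,A_E(\tht)x)$ on $\T\times\R^2$, where
$$
A_E(\tht)=\begin{pmatrix}0&1\\-1&\la f(\tht)-E\end{pmatrix},\qquad E\in\R,\ \la>0 .
$$
It generates the solutions of $H_\tht u=Eu$ for the operator
$$
(H_\tht u)_n=-(u_{n+1}+u_{n-1})+\la f(\tht+n\om)u_n,
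$$
whose spectrum $\sigma(H)$ in $l^2(\Z)$ is the same for all $\tht$. The Lyapunov exponent is
$$
\gamma(E)=\inf_{n\ge1}\frac1n\int_\T\log\|A_E(\tht+(n-1)\om)\cdots A_E(\tht)\|\,d\tht .
$$

Bjerkl\"ov \cite[Theorem 1]{Bj} considered a Diophantine $\om$ and a $C^2$ function $f$ with exactly two critical points, both non-degenerate. He proved that for large $\la$ one has $\gamma(E)\ge\frac23\log\la$ for all $E$, and that every edge of a spectral gap is an eigenvalue of some $H_\tht$. Our purpose is to find the natural range of validity of such a lower bound, both in $f$ and in $\om$.

We say that $f\in C^m(\T)$ is of \emph{type $m$} if, for every $t\in\R$, the function $f-t$ has at most $m$ zeros counted with multiplicity. In particular $f',\dots,f^{(m)}$ have no common zero. Writing $|x|$ for the distance from $x\in\T$ to $0$, we put
$$
\beta(\om)=\limsup_{q\to\infty}\frac1q\log\frac1{|q\om|}.
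$$
Thus $\beta(\om)<\infty$ if and only if there is $b\ge1$ such that
\begin{equation}\label{AC}
|q\om|\ge e^{-b|q|}\quad\text{for all }q\in\Z\setminus\{0\}.
\end{equation}

\begin{thm}\label{T1}
Let $m\ge2$, let $f\in C^m(\T)$ be of type $m$, and let $\om$ satisfy \eqref{AC}. There are $c=c(m)>0$ and $\la_0=\la_0(f,m,b)$ such that for $\la>\la_0$
\begin{equation}\label{main}
\Big|\gamma(E)-\int_\T\log|\la f(\tht)-E|\,d\tht\Big|\le\la^{-c}\quad\text{for all }E\in\R .
\end{equation}
In particular $\gamma(E)\ge\log\la-C(f)$ for all $E$. If $m=2$ and $E$ is an edge of an open gap of $\sigma(H)$, then for some $\tht$ the equation $H_\tht u=Eu$ has a non-zero solution which decays exponentially at $\pm\infty$.
\end{thm}

\begin{rem}
a) A $C^m$ Morse function with at most $m$ critical points is of type $m$. Hence the case $m=2$ contains \cite[Theorem 1]{Bj}.

b) By Rolle's theorem and compactness, a $C^\infty$ function is of type $m$ for some $m$ unless all its derivatives vanish at one point. So \eqref{main} holds for all non-flat $C^\infty$ functions.

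c) By \eqref{main}, $\inf_E\gamma(E)-\log\la$ tends to $\min_t\int\log|f-t|\,d\tht$. The lower bound is thus optimal up to $o(1)$.
\end{rem}

One might hope that $C^2$ regularity suffices for all Morse functions, or that no arithmetic condition is needed. The next two theorems show that both hopes are false. A property is \emph{generic} if it holds on a dense $G_\delta$ set.

\begin{thm}\label{T2}
Let $\om$ be irrational and $s\ge1$ an integer. Let $\mathcal U_s\subset C^s(\T)$ be the open set of functions which have a regular value with more than $s$ preimages.
\begin{enumerate}
\item[(a)] For every $f\in\mathcal U_s$ there are $f_j\in C^\infty(\T)$ with $f_j\to f$ in $C^s$, couplings $\la_j\to\infty$ and energies $E_j$, such that $\gamma(E_j)=0$ for the potential $\la_jf_j$.
\item[(b)] For generic $f\in\mathcal U_s$ we have $\liminf_{\la\to\infty}\inf_{E}\gamma(E)=0$.
\end{enumerate}
\end{thm}

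\begin{thm}\label{T3}
Let $\beta(\om)=\infty$. For generic $f\in C^\infty(\T)$ we have $\gamma(\min\sigma(H))=0$ for every rational $\la>0$.
\end{thm}

\begin{rem}
a) Let $s\ge2$ and $\beta(\om)<\infty$. A generic $f\in C^s(\T)$ is Morse with distinct critical values, and is then either of type $s$ or in $\mathcal U_s$. So, for generic $f\in C^s(\T)$,
$$
\liminf_{\la\to\infty}\inf_E\gamma(E)>0\iff f\text{ takes no value more than }s\text{ times}.
$$

b) A Morse function with more than two critical points has a regular value with at least four preimages. Hence the assumption of two critical points in \cite{Bj} cannot be dropped in $C^2$, nor in $C^3$.

c) Functions of type $2$ form an open subset of $C^\infty(\T)$. So the bound \eqref{main} holds for all of them precisely when $\beta(\om)<\infty$.

d) We prove the statement on gap edges only for $m=2$. In Theorem \ref{T2}(b) we do not claim that one fixed $f$ has an exponent exactly equal to zero for arbitrarily large couplings.
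\end{rem}

We now compare with earlier work. For non-constant analytic $f$, uniform positivity at large coupling holds for all frequencies, by Herman \cite{H} and Sorets--Spencer \cite{SS}. The analytic analogue of \eqref{main} is due to Han--Marx \cite{HM}. Non-flat Gevrey functions were treated, under Diophantine conditions, by Eliasson \cite{E} and Klein \cite{Kl}.

In finite regularity, the known results for a fixed frequency and all energies concern two critical points. This theory starts with Sinai \cite{Sin} and Fr\"ohlich--Spencer--Wittwer \cite{FSW}. Wang--Zhang \cite{WZ} obtained $\gamma(E)\ge(1-\ve)\log\la$, and the Diophantine condition was relaxed to classes of Liouville frequencies in \cite{LK,LWY}. The problem of allowing more critical points is raised in \cite{WZ,JM}. To our knowledge, previous results in this direction require excluding energies or frequencies, or varying the potential \cite{Bj05,C}. The most recent one \cite{Bj26} treats $C^2$ Morse functions for a set of frequencies of positive measure which depends on $E$.

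On the negative side, Wang--You \cite{WY} produced zero exponents by smooth perturbations of a degenerate potential; see also \cite{XZ}. The idea of flattening a tangency, used in Theorem \ref{T2}, comes from their work. In our examples the potential may be Morse, and the degeneracy is created by a multiple resonance.

The proof of Theorem \ref{T1} also borrows several ideas. Following a bounded number of zeros of finite-volume determinants from scale to scale goes back to Bourgain \cite{Bo}. For general analytic potentials this was done by Cao--Shi--Zhang \cite{CSZ}, who also choose scales by the pigeonhole principle. Lemma \ref{AP} is a form of the avalanche principle of Goldstein--Schlag \cite{GS}, and Lemma \ref{A1} is a relative of Eliasson's lemma on transversality of products \cite{E}. The new point is a real-variable count of zeros which uses exactly $m$ derivatives.

Section \ref{S2} fixes notation and contains basic estimates. The inductive construction is in Section \ref{S3}, and Theorem \ref{T1} is deduced from it in Section \ref{S4}. Theorems \ref{T2} and \ref{T3} are proved in Section \ref{S5}, which does not depend on the induction. Appendix A contains two lemmas on $C^m$ functions, and Appendix B constructs the multiple resonance.

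\section{Notation and basic estimates}\label{S2}

\subsection{Notation}
We shall use the following standard facts; see \cite{DF,Te}.
\begin{itemize}
\item[(F1)] $\gamma(E)$ is upper semicontinuous in $\la f-E\in C^0(\T)$. If $\gamma(E)>0$, then for a.e.\ $\tht$ each non-zero solution of $H_\tht u=Eu$ grows or decays exponentially at $+\infty$.
\item[(F2)] If $E\in\sigma(H)$, then $H_\tht u=Eu$ has a bounded non-zero solution for some $\tht$.
\item[(F3)] By the Thouless formula, $\gamma$ decreases on $(-\infty,\min\sigma(H)]$.
\item[(F4)] For a $q$-periodic potential, the trace of the transfer matrix over a period is $\prod_{i=1}^q(e_i-E)$, where the $e_i$ lie in the spectrum. It equals $2$ at the bottom $E_0$ of the spectrum. For $E\le E_0$ the Floquet solutions can be chosen positive.
\end{itemize}

Put $\ve=1/\la$, $t=E/\la$ and $v=f-t$. For a finite interval $\La=[n_-,n_+)\subset\Z$ let
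$$
T_\La(\tht)=\ve^{|\La|}A_E(\tht+(n_+-1)\om)\cdots A_E(\tht+n_-\om),\qquad\text{so that}\quad\det T_\La=\ve^{2|\La|}.
$$
For these matrices $\|\cdot\|$ is the Hilbert--Schmidt norm. For a function $g$ we write
$$
\jet{g}_\nu(\tht)=\max_{0\le j\le\nu}|g^{(j)}(\tht)|.
$$
If $I$ is an arc, $2I$ is the concentric arc of twice the length.

\subsection{Basic lemmas}
Until the end of Section \ref{S4} we assume the hypotheses of Theorem \ref{T1}. The operator norm of $A_E$ is at most $\la|v|+1$, so
\begin{equation}\label{upper}
\gamma(E)\le\log\la+\int_\T\log(|v|+\ve)\,d\tht .
\end{equation}
If $|u_n|\ge|u_{n-1}|$, then a solution satisfies $|u_{n+1}|\ge(\la|v(\tht+n\om)|-1)|u_n|$. Hence
\begin{equation}\label{cone}
\|T_\La(\tht)\|\ge\prod_{n\in\La}\big(|v(\tht+n\om)|-\ve\big)\quad\text{if }|v(\tht+n\om)|\ge2\ve\text{ for all }n\in\La .
\end{equation}
These two bounds prove \eqref{main} when $|t|\ge\max|f|+1$. From now on $|t|\le\max|f|+1$. We fix $B=B(f,m)\ge2$ such that, for non-empty $\La$, the norms of $T_\La$ and of its partial derivatives in $(\tht,t)$ of order at most $m$ are bounded by $B^{|\La|}$.

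For $2\times2$ matrices $X,Y,Z$, expanding the products gives
\begin{equation}\label{id}
(ZY)_{ij}(YX)_{kl}-(ZYX)_{il}Y_{kj}=\pm Z_{i,3-k}\,X_{3-j,l}\det Y .
\end{equation}
Taking the Euclidean norm over the four indices, we get
\begin{equation}\label{idn}
\|ZYX\|\,\|Y\|\ge\|ZY\|\,\|YX\|-|\det Y|\,\|Z\|\,\|X\| .
\end{equation}

\begin{lem}\label{AP}
Fix $\tht$, $\ell\ge1$ and $\delta\in(0,1)$. Put $\kappa=\delta B^{-2\ell}/2$ and assume $\ve^{2\ell}\le\kappa^4$. Suppose that $\|T_{\La'}\|\ge\delta$ for all $\La'\subset\La$ with $|\La'|\le2\ell$. Then, for adjacent non-empty intervals $\La_1,\La_2\subset\La$,
$$
\alpha(\La_1,\La_2):=\frac{\|T_{\La_1\cup\La_2}\|}{\|T_{\La_1}\|\,\|T_{\La_2}\|}\ge\frac\kappa2 .
$$
\end{lem}

\begin{proof}
If both lengths are at most $\ell$, then $\alpha\ge2\kappa$. For consecutive intervals $\La_1,\La_2,\La_3$ with $|\La_2|=\ell$, inequality \eqref{idn} gives
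$$
\alpha(\La_1,\La_2\cup\La_3)\ge\alpha(\La_1,\La_2)-\frac{\ve^{2\ell}}{\delta^2\alpha(\La_2,\La_3)} .
$$
The subtracted term is at most $\kappa/4$ when $\alpha(\La_2,\La_3)\ge\kappa$. By induction on the length of the second interval, $\alpha\ge\kappa$ whenever the first one has length at most $\ell$. By symmetry, $\alpha\ge\kappa$ whenever the second one has length at most $\ell$. One more application of the inequality gives the general case.
\end{proof}

\begin{lem}\label{count}
For each $L\ge1$ there is $q\ge1$ with the following property. Among at most $L$ consecutive points of an orbit of the rotation, the number lying in an arc of length at most $e^{-y}$ is at most
$$
1+4Le^{-y}+2Lq^{-1}\mathbf 1_{\{y\le bq\}} .
$$
\end{lem}

\begin{proof}
Let $q$ be the largest continued fraction denominator of $\om$ not exceeding $L$. The points are at mutual distances at least $|q\om|\ge e^{-bq}$, so for $y>bq$ at most one lies in the arc. In general, split them into at most $2L/q$ blocks of at most $q$ consecutive points. Each block is $1/(2q)$-separated, and so has at most $2qe^{-y}+1$ points in the arc.
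\end{proof}

\section{The induction}\label{S3}

\subsection{Comments on the approach}
At step $k$ we have a few small arcs. Along a stretch of orbit which stays away from them, $T_\La$ is not too small. On each arc, some entry of a transfer matrix has a non-vanishing derivative of order $\nu$, and these orders add up to at most $m$.

To pass to the next step we look at a finer scale. There each entry may split into several near-zeros, and by Lemma \ref{A2} their orders add up to at most $\nu$. Near-zeros which lie almost on one orbit are then merged into one longer box. By \eqref{id} and Lemma \ref{A1}, orders at most add under merging. So the total never exceeds $m$, and the various kinds of resonance need not be distinguished. The boxes have length $O(\log(1/r)/\log\la)$, where $r$ is the size of the arcs. This is why the crude bound $B^{|\La|}$ and the weak condition \eqref{AC} are enough.

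We fix the constants
$$
P=3m^2,\qquad a=2P+3m+3,\qquad a_1=(m+1)(a+2),\qquad C_1=8\cdot100^{P^2}+(2a_1)^{P^2}.
$$
In Sections \ref{S3} and \ref{S4}, $C$ denotes constants depending only on $m$. We take an integer $K=K(m)$ which is large compared with all of them, and put
$$
\tau=K^{-2}\log\la,\qquad\text{so that}\quad\ve=e^{-\tau K^2}.
$$
Finally $\la$, and hence $\tau$, is large in terms of $f$, $b$ and $K$. No largeness condition depends on $k$ or $E$.

The data at step $k$ are an integer $\ell_k$, a radius $r_k$, a set $Z_k\subset\T$ of at most $P$ points, and integer weights $\nu_z\ge0$ $(z\in Z_k)$ with $\sum\nu_z\le m$. The arcs $I_z=[z-r_k,z+r_k]$ are disjoint, and $X_k$ is their union. Given $\tht$, an integer $n$ is a \emph{$k$-visit} if $\tht+n\om\in X_k$. An interval $\La$ is \emph{$k$-free} if there is no $k$-visit within distance $\ell_k/4$ of $\La$.

\subsection{The base case}
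Let $\ell_0=0$. Given $t_0$, let $Z_0$ be the set of zeros of $f-t_0$, with the multiplicities as weights. Choose $r_0$ so small that the arcs are disjoint, that $f^{(\nu_z)}\ne0$ on $2I_z$, and that the following holds for $k=0$:
\begin{equation}\label{once}
\text{no arc }I_z\ (z\in Z_k)\text{ is visited twice in }10C_1K^{k+1}\text{ consecutive iterates.}
\end{equation}
For all $t$ near $t_0$ we then have, with some $c_0\in(0,r_0]$,
\begin{equation}\label{base}
|v^{(\nu_z)}|\ge c_0\text{ on }2I_z,\qquad|v|\ge c_0\text{ outside }X_0 .
\end{equation}
By compactness finitely many such choices serve all $t$, so $c_0$ can be taken to depend only on $f,m,b$. For $z\in Z_0$ we put $\La_z=\{0\}$ and $g_z=v$. By Lemma \ref{A2}(a),
\begin{equation}\label{sub}
\text{for }\delta<c_0\text{ the set }\{|v|<\delta\}\text{ is covered by }P\text{ arcs of length }2(m!\,\delta/c_0)^{1/m}.
\end{equation}

\subsection{The inductive step}

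\begin{prop}\label{ind}
For each $k\ge1$ there are data as above, with $\ell_k$ divisible by $8$ and
\begin{equation}\label{size}
K^k\le\ell_k\le C_1K^k,\qquad\tau K^k\le\log(1/r_k)\le C_1\tau K^k,
\end{equation}
such that the following hold for all $\tht$.
\begin{itemize}
\item[$(\mathcal A)_k$] Distinct $k$-visits are more than $10\ell_k$ apart.
\item[$(\mathcal B)_k$] For each $z\in Z_k$ there are an interval $\La_z$ with $[-\ell_k,\ell_k]\subset\La_z\subset[-2\ell_k,2\ell_k]$ and an entry $g_z$ of $T_{\La_z}$, such that $|g_z^{(\nu_z)}|\ge r_k$ on $2I_z$.
\item[$(\mathcal C)_k$] If $\La$ is $k$-free and $|\La|\le\ell_k$, then $\|T_\La(\tht)\|\ge r_k^{a_1}$.
\end{itemize}
\end{prop}

Note that \eqref{AC} and \eqref{size} imply \eqref{once} for $k\ge1$. We assume that the steps up to $k$ have been completed, and first prove two lemmas. Let $N_j(\La)$, $j\ge1$, be the number of $j$-visits within distance $\ell_j/4$ of $\La$, and let
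$$
\psi=\log\max\{|v|,\,r_1^{a_1}/2\}-\ve^{1/2}.
$$

\begin{lem}\label{long}
Let $k\ge1$ and let $\La$ be $k$-free. Then
\begin{equation}\label{cost}
\log\|T_\La(\tht)\|\ge\sum_{n\in\La}\psi(\tht+n\om)-C\sum_{j=1}^{k-1}\tau K^{j+1}N_j(\La).
\end{equation}
If moreover $|\La|\le3C_1K^{k+1}$, then $\|T_\La(\tht)\|\ge e^{-C\tau K^k}$.
\end{lem}

\begin{proof}
Let $k=1$. Since $r_1^{a_1}\ge4\ve^{1/2}$, condition $(\mathcal C)_1$ for single sites gives $|v(\tht+n\om)|\ge r_1^{a_1}/2$ on $\La$. So \eqref{cost} follows from \eqref{cone}.

Let $k>1$. Cut $\La$ into the short intervals $\La\cap[n-\ell_{k-1}/4,n+\ell_{k-1}/4]$, where $n$ is a $(k-1)$-visit, and the pieces which remain. This takes at most $2N_{k-1}(\La)$ cuts. By $(\mathcal C)_k$, Lemma \ref{AP} applies with $\ell=\ell_k/2$ and $\delta=r_k^{a_1}$; indeed $\kappa\ge e^{-C\tau K^k}$, while $\ve^{\ell_k}\le e^{-\tau K^{k+2}}$. So each cut costs at most $C\tau K^k$ in the logarithm of the norm.

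On a short interval, $(\mathcal C)_k$ and $\psi\le\log B$ give $\log\|T\|\ge\sum\psi-C\tau K^k$. The remaining pieces are $(k-1)$-free, and we apply the induction hypothesis to them. They are more than $\ell_{k-1}/2$ apart, so a $j$-visit with $j\le k-2$ is counted for at most one piece. Adding up gives \eqref{cost}, with a constant independent of $k$.

For the last statement, let $N_0(\La)$ be the number of $n\in\La$ with $|v(\tht+n\om)|<e^{-\tau/K}$. Then
$$
\sum_{n\in\La}\psi(\tht+n\om)\ge-|\La|(\tau/K+1)-C\tau KN_0(\La)\ge-C\tau K^k-C\tau KN_0(\La).
$$
Put $y_j=\tau K^{j-1}/(2m)$. By \eqref{sub} and \eqref{size}, for each $j\ge0$ the number $N_j(\La)$ counts points in $P$ arcs of length at most $e^{-y_j}$. Apply Lemma \ref{count} with $L=4C_1K^{k+1}$. We have $\tau K^{j+1}=2mK^2y_j$, $\sum_jy_je^{-y_j}\le C$ and $\sum_{y_j\le bq}y_j\le2bq$. Therefore
$$
\sum_{j=0}^{k-1}\tau K^{j+1}N_j(\La)\le2P\tau K^k+CbK^2L\le C\tau K^k,
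$$
because $\tau\ge bK^3$.
\end{proof}

Now let $k\ge0$, $\tht\in\T$ and $|\La|\le3C_1K^{k+1}$. Let $n_1<\dots<n_p$ be the $k$-visits within distance $\ell_k/4$ of $\La$, say $\tht+n_i\om\in I_{z_i}$. By \eqref{once}, $p\le P$. We put
$$
\La'=\La\cup\bigcup_i(n_i+\La_{z_i}).
$$

\begin{lem}\label{glue}
There is an entry $g$ of $T_{\La'}$ with the following property. Let $\tau K^{k+1}\le\log(1/\delta)\le(m+1)C_1\tau K^{k+1}$ and $|\tht'-\tht|\le\delta^3$. If
$$
\jet{g_{z_i}}_{\mu_i}(\tht'+n_i\om)\ge\delta\quad(1\le i\le p)\qquad\text{and}\qquad\mu=\sum\mu_i\le m,
$$
then $\jet g_\mu(\tht')\ge\delta^a$.
\end{lem}

\begin{proof}
Any product of at most $2P+3$ entries of transfer matrices over subintervals of $\La'$ has $C^m$ norm at most $B^{CK^{k+1}}\le1/\delta$.

Let $k\ge1$. Remove the intervals $[n_i-\ell_k/4,n_i+\ell_k/4]$ from $\La$, and discard any remaining piece which lies in one of the boxes $n_i+\La_{z_i}$. The other pieces are $k$-free. By Lemma \ref{long}, the transfer matrix of each has an entry of modulus at least $\frac12e^{-C\tau K^k}\ge2\delta$ at $\tht$, and hence at least $\delta$ at $\tht'$. For each piece we select its largest entry at $\tht$, and for each box we select $g_{z_i}(\cdot+n_i\om)$.

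By $(\mathcal A)_k$, the pieces and the boxes form a chain of at most $2P+1$ intervals with union $\La'$. Consecutive ones overlap in at least $\ell_k/2$ sites, and non-consecutive ones are disjoint. Apply \eqref{id} along the chain, each time with $Y$ the transfer matrix of the next overlap. This shows that the product of the selected entries equals $gh+R$. Here $g$ is an entry of $T_{\La'}$, $h$ is a product of entries of the overlaps, and
$$
\|R\|_{C^m}\le2P\ve^{\ell_k}/\delta\le2Pe^{-\tau K^{k+2}}/\delta\le\delta^a .
$$
Lemma \ref{A1} now gives the result.

If $k=0$, let $g$ be the lower right entry of $T_\La$. It differs from $\prod_{n\in\La}v(\cdot+n\om)$ by at most $\ve B^{CK}\le\delta^a$ in $C^m$. The factors with $n\ne n_1,\dots,n_p$ have a product of modulus at least $c_0^{|\La|}\ge2\delta$ at $\tht$. We treat this product as one factor and apply Lemma \ref{A1} with $h=1$.
\end{proof}

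\begin{proof}[Proof of Proposition \ref{ind}]
We construct step $k+1$. Let $\eta=r_k$ if $k\ge1$, and $\eta=c_0$ if $k=0$. Thus $|g_z^{(\nu_z)}|\ge\eta$ on $2I_z$ for $z\in Z_k$.

\smallskip
\emph{Step 1 (the new data; verifying $(\mathcal A)_{k+1}$).} Apply Lemma \ref{A2}(a) to $g_z$ on $I_z$, for each $z\in Z_k$ with $\nu_z\ge1$. Let $Y$ be the union of the sets obtained. It has at most $3m\sum\nu_z\le P$ points, and
\begin{equation}\label{Y}
|g_z(x)|\ge\eta\min\{1,\dist(x,Y)\}^m/m!\qquad(x\in I_z,\ z\in Z_k).
\end{equation}
For $0\le j\le P^2$ put
$$
R_j=100^jK^{k+1},\qquad s_j=\exp\big(-(2a_1)^{P^2-j}\tau K^{k+1}\big).
$$
For $y,y'\in Y$ write $y\sim_jy'$ if $|y-y'+n\om|\le s_j$ for some $|n|\le R_j$. These relations increase with $j$, so $\sim_j$ and $\sim_{j+1}$ coincide for some $j<P^2$. Fix this $j$ and put
$$
\ell=\ell_{k+1}=8R_j,\qquad\rho=s_{j+1},\qquad r=r_{k+1}=\rho^{a_1}=\sqrt{s_j}.
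$$
Then \eqref{size} holds, and $\rho\le\eta^2$. Let $Z_{k+1}$ be a maximal subset of $Y$ in which no two distinct points are related by $\sim_{j+1}$. We have:
\begin{itemize}
\item[(i)] $|w-w'+n\om|>\rho$ for $w,w'\in Z_{k+1}$ and $|n|\le10\ell$, unless $w=w'$ and $n=0$;
\item[(ii)] each $y\in Y$ is within $r/2$ of a point $w+n\om$ with $w\in Z_{k+1}$ and $|n|\le\ell/8$.
\end{itemize}
For $w=w'$, (i) follows from \eqref{AC}. Property (ii) follows from maximality and the choice of $j$. As $\rho>2r$, (i) gives $(\mathcal A)_{k+1}$ and the disjointness of the new arcs.

\smallskip
\emph{Step 2 (verifying $(\mathcal C)_{k+1}$).} Let $\La$ be $(k+1)$-free, with $|\La|\le\ell$, and let $n_i$ be as in Lemma \ref{glue}. Then $\dist(\tht+n_i\om,Y)\ge r/2$. Otherwise (ii) would give a $(k+1)$-visit within distance $\ell/8+\ell_k/4\le\ell/4$ of $\La$. By \eqref{Y}, $|g_{z_i}(\tht+n_i\om)|\ge r^{m+1}$. Lemma \ref{glue}, with all $\mu_i=0$, gives $\|T_{\La'}(\tht)\|\ge r^{(m+1)a}$. Since $\La'\setminus\La$ has at most $5\ell_k$ sites,
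$$
\|T_\La(\tht)\|\ge r^{(m+1)a}B^{-5\ell_k}\ge r^{a_1}.
$$

\emph{Step 3 (the weights; verifying $(\mathcal B)_{k+1}$).} For $w\in Z_{k+1}$ use Lemma \ref{glue} with $\tht=w$ and $\La=[-\ell,\ell]$. Let $\La_w=\La'$ and $g_w=g$. Put $\delta=\rho^{m+1}$, so that $r=\delta^{a+2}$.

Consider the points $x=w+n_i\om\in X_k$ which arise from all $w\in Z_{k+1}$ together. By (i) they are $\rho$-separated. Apply Lemma \ref{A2}(b) in each arc $I_z$, $z\in Z_k$. We obtain integers $\mu(x)\ge0$ such that
$$
\sum_{x\in I_z}\mu(x)\le\nu_z\qquad\text{and}\qquad\jet{g_z}_{\mu(x)}(x)\ge c(m)\eta\rho^m\ge2\delta .
$$
It follows that $\jet{g_z}_{\mu(x)}\ge\delta$ on $[x-2r,x+2r]$. If $\mu(x)<m$, this is the mean value theorem. If $\mu(x)=m$, then $\nu_z=m$ and $|g_z^{(m)}|\ge\eta$ on all of $2I_z$.

Let $\mu_w$ be the sum of $\mu(x)$ over the points $x$ arising from $w$. Then $\sum_w\mu_w\le m$, and Lemma \ref{glue} gives
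$$
\jet{g_w}_{\mu_w}\ge\delta^a\quad\text{on }2I_w .
$$
On $2I_w$, each derivative of $g_w$ of order less than $m$ differs from its value at $w$ by at most $2r/\delta\le\delta^a/4$. Suppose $|g_w^{(i)}(w)|\ge\delta^a/2$ for some $i\le\min\{\mu_w,m-1\}$. Then we put $\nu_w=i$. If there is no such $i$, then $\mu_w=m$ and $|g_w^{(m)}|\ge\delta^a$ throughout $2I_w$, and we put $\nu_w=m$. In both cases $\nu_w\le\mu_w$ and $|g_w^{(\nu_w)}|\ge\delta^a/4\ge r$ on $2I_w$.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S4}

\subsection{The Lyapunov exponent}
Fix $N$. The set of $\tht$ for which $[0,N)$ is not $k$-free has measure at most $2Pr_k(N+\ell_k)$, and this tends to $0$. So for a.e.\ $\tht$ the estimate \eqref{cost} holds for $\La=[0,N)$, with the sum extended over all $j\ge1$. Moreover $\int N_j(\La)\,d\tht\le2Pr_j(N+\ell_j)$. We integrate, divide by $N$ and let $N\to\infty$. This gives
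$$
\gamma(E)-\log\la\ge\int_\T\log|v|\,d\tht-\ve^{1/2}-C\sum_{j\ge1}\tau K^{j+1}e^{-\tau K^j}.
$$
Since $e^{-\tau K}=\la^{-1/K}$, the total error is at most $\la^{-1/(2K)}$.

By \eqref{sub}, the measure of $\{|v|<\delta\}$ is $O(\delta^{1/m})$, uniformly in $t$. Hence $\int\log|v|$ is bounded below, and $\int\log(1+\ve/|v|)=O(\ve^{1/m})$. Together with \eqref{upper} this proves \eqref{main}, with $c=1/(2K)$.

\subsection{Gap edges}
Let $m=2$ and let $E$ be an edge of an open gap. By (F2) there is a bounded non-zero solution $u$ for some $\tht$. Put $U_n=(u_{n-1},u_n)^T$. After scaling and shifting the phase, $\sup|U_n|=1$ and $|U_0|\ge1/2$. We show that $u$ decays exponentially.

Let $n_-<n<n_+$, $X=T_{[n_-,n)}$, $Z=T_{[n,n_+)}$ and $e=U_n/|U_n|$. Then
$$
|Ze|=\ve^{n_+-n}\frac{|U_{n_+}|}{|U_n|},\qquad|X^Te^\perp|=|\det X|\,|X^{-1}e|=\ve^{n-n_-}\frac{|U_{n_-}|}{|U_n|}.
$$
Writing $ZX=Z\big(ee^T+e^\perp(e^\perp)^T\big)X$, we obtain
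\begin{equation}\label{small}
\|ZX\|\,|U_n|\le\ve^{n_+-n}\|X\|+\ve^{n-n_-}\|Z\| .
\end{equation}

Call $n$ \emph{$k$-large} if $|U_n|\ge\ve^{\ell_k/20}$. For such $n$ let $\La_0=[n-\ell_k/8,n+\ell_k/8)$. By \eqref{small},
$$
\|T_{\La_0}(\tht)\|\le\ve^{\ell_k/20}<r_k^{a_1}\le r_k^{20}.
$$
By $(\mathcal C)_k$ there is a $k$-visit $n'$ with $|n'-n|\le3\ell_k/8$, say $\tht+n'\om\in I_z$. The box $n'+\La_z$ is a union of consecutive intervals $\La_-,\La_0,\La_+$ with $|\La_\pm|\ge\ell_k/2$. Thus
$$
g:=g_z(\cdot+n'\om)=\xi_+^T\,T_{\La_0}\,\xi_-,
$$
where $\xi_-$ is a column of $T_{\La_-}$ and $\xi_+^T$ is a row of $T_{\La_+}$. Since $B^{5\ell_k}\le1/r_k$, we get $|g(\tht)|\le r_k^{19}$. So $\nu_z\ge1$.

We claim that $\nu_z=2$ if $k$ is large. Suppose $\nu_z=1$. Choose $t'=t\pm r_k^{10}$ such that $E'=\la t'$ lies in the gap; then $\dist(E',\sigma(H))=\la r_k^{10}$. Passing from $t$ to $t'$ changes $g$ by at most $r_k^9$ in $C^1$. So the new $g$ has a zero $\tht'$ with $|\tht'-\tht|\le4r_k^8$ and $|g'(\tht')|\ge r_k/2$. At $(\tht',t')$ we have $\|T_{\La_0}\|\le r_k^6$, so the product rule gives
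$$
r_k/2\le2r_k^5+r_k^{-1}\min\{|\xi_-|,|\xi_+|\}.
$$
Hence $|\xi_\pm|\ge r_k^3$.

Since $g(\tht')=0$, there is a solution $u'$ of $H_{\tht'}u'=E'u'$ for which $U'$ is parallel to a coordinate vector at both ends of the box. From the two ends of the box to the corresponding ends of $\La_0$, the norm of $U'$ is multiplied by $\la^{|\La_\pm|}|\xi_\pm|\ge\la^{\ell_k/2}r_k^3$. Restricting $u'$ to the box, we find
$$
\dist(E',\sigma(H))\le2\la^{-\ell_k/2}r_k^{-3}<r_k^{10},
$$
a contradiction. This proves the claim.

At most one arc has weight $2$, and the site $0$ is $k$-large. By \eqref{once}, for large $k$ no site with $2\ell_k<|n|\le2\ell_{k+1}$ is $k$-large. Since $\ell_{k+1}\le C_1K\ell_k$, we conclude that $|U_n|\le\ve^{|n|/(40C_1K)}$ for large $|n|$. \qed

\section{Proof of Theorems \ref{T2} and \ref{T3}}\label{S5}

\subsection{Proof of Theorem \ref{T2}}
By (F1), the set of $f\in\mathcal U_s$ with $\gamma(E)<1/n$ for some $\la>n$ and some $E$ is open. By (a) it is dense, so (b) follows from Baire's theorem. We prove (a).

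Let $t$ be a regular value of $f$ with $m>s$ preimages; $m$ is even. We take $E=\la t$ and perturb $v=f-t$. Let $\HH=\ve(H_\tht-E)$, which has diagonal entries $v(\tht+n\om)$ and off-diagonal entries $-\ve$. Let $\HH_\La$ be its restriction to $\La$.

\smallskip
\emph{Step 1 (a zero of order $m$).} Approximate $v$ in $C^s$ by a trigonometric polynomial with exactly $m$ zeros, all simple. Orbits are dense, so after subtracting a small interpolating polynomial and translating the circle we may assume that
\begin{equation}\label{zeros}
\begin{gathered}
\text{the zeros of }v\text{ are }x_j=n_j\om,\qquad n_1<\dots<n_m=0,\qquad v'(x_j)v'(x_{j+1})<0,\\
\text{and the gaps }g_j=n_{j+1}-n_j\text{ satisfy }2\le g_1<\dots<g_{m-1}=:g .
\end{gathered}
\end{equation}
Let $q$ be a large continued fraction denominator of $\om$, and define the parameters by
$$
r=3/q=\ve^M,\quad M=(m+s+1)(g+1),\qquad\delta=r^\nu,\qquad N=4M\nu+4|n_1| .
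$$
Here $\nu$ is a large integer depending only on $m$ and $s$. Thus $\ve^{N/2}\le\delta^2$, and any $q$ consecutive points of an orbit meet $[-r/2,r/2]$. We let $q\to\infty$, so that $\la\to\infty$. In expressions $r^{-C}$ the exponent $C$ depends only on $m$ and $s$, and not on $\nu$. Factors independent of $q$ are absorbed in $r^{-C}$.

Replace $v$ by the function $v_\la$ of Lemma \ref{B1}, and let $F,F_\pm,\rho_0$ be as there. We may assume that visits to $[-\rho_0,\rho_0]$ are more than $10N$ apart. The Schur complement of $\HH_{[-N,N]}$ onto the site $0$ is
$$
d(\tht)=\frac{F(\tht)}{F_-(\tht)F_+(\tht)}=\tht^mh(\tht).
$$
On $[-4r,4r]$, Cauchy's estimates show that $h$ and $1/F_\pm$ have $C^s$ norms $o(1/r)$. Also $|h|$ is bounded below there, independently of $q$. Replacing $v$ by $-v$ changes the sign of $d$ and does not change $\gamma$, so we may assume $h>0$.

\smallskip
\emph{Step 2 (flattening).} Let $\xi:\R\to[0,1]$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Put
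$$
\Xi(\tht)=\xi(\tht/r)^{2s},\qquad d_1=(1-\Xi)\delta+\Xi d,\qquad v_1=v_\la+(1-\Xi)(\delta-d).
$$
Since $m>s$,
$$
\|v_1-v_\la\|_{C^s}=O\big(\delta r^{-s}+r^{m-s}\|h\|_{C^s}\big)=o(1).
$$
From now on $\HH$ has the potential $v_1$.

Call a positive function $G$ \emph{tame} if $|G^{(j)}|\le\Gamma^jG$ for $1\le j\le s$, where $\Gamma=r^{-C}\delta^{-1/(2s)}$. Reciprocals of tame functions are tame. A product of $k$ tame functions satisfies the same bounds with $k\Gamma$ in place of $\Gamma$. On $[-4r,4r]$ we have
$$
d_1\ge\max\{\delta,r^{m+1}\Xi\}\qquad\text{and}\qquad|d_1^{(j)}|\le r^{-C}\Xi^{1-j/(2s)}\quad(1\le j\le s).
$$
Hence $d_1$ is tame.

\smallskip
\emph{Step 3 (eliminating the other sites).} Fix $\tht$ and let $S=\{n:|\tht+n\om|\le3r\}$. When we differentiate in $\tht$, we keep $S$ fixed. Let $\Pi$ be the interval between two consecutive points of $S$, so that $10N\le|\Pi|<q$. We claim that
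\begin{equation}\label{green}
\|\HH_\Pi^{-1}\|\le r^{-C}.
\end{equation}
To see this, we attach a box in $\Pi$ to each $n\in\Pi$. If $\tht+n\om$ is not within $\rho_0$ of any $x_j$, the box is $\{n\}$, where the potential is bounded away from zero. Otherwise $n'=n-n_j$ satisfies $|\tht+n'\om|\le\rho_0$ for some $j$. If $n'\notin S$, the box is $n'+[-N,N]$. If $n'\in S$, then $n'$ bounds $\Pi$ on the right, and the box is $n'+[-N,-1]$.

In the last two cases the determinant of the box has modulus at least $r^{m+1}$, by Lemma \ref{B1}. By Cramer's rule, the $(n,n'')$ entry of its inverse is at most $r^{-m-2}\ve^{|n-n''|}$. Moreover $n$ is at distance at least $N/2$ from each end of the box which is not an end of $\Pi$. Given a vector $u$ on $\Pi$, we solve for $u_n$ in the box of a site where $|u_n|$ is maximal. This gives
$$
\|u\|_\infty\le r^{-C}\|\HH_\Pi u\|_\infty+\tfrac12\|u\|_\infty,
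$$
and \eqref{green} follows because $\HH_\Pi$ is symmetric. The derivatives of $\HH_\Pi^{-1}$ up to order $s$ are then also bounded by $r^{-C}$.

The Schur complement $J$ of $\HH$ onto $S$ is tridiagonal. Its off-diagonal entries are $-t_\Pi$ and its diagonal entries are $D_n$, where
$$
t_\Pi=\frac{\ve^{|\Pi|+1}}{\det\HH_\Pi},\qquad D_n=v_1(\tht+n\om)-\ve^2\HH_{\Pi_-}^{-1}(n-1,n-1)-\ve^2\HH_{\Pi_+}^{-1}(n+1,n+1),
$$
and $\Pi_\pm$ are the intervals next to $n$. If $\Pi_\pm$ are replaced by their $N$ sites closest to $n$, then $D_n$ becomes $d_1(\tht+n\om)$. The corner entries of the inverses of these shorter boxes are $\ve^{N-1}/F_\pm$, and $t_\Pi$ is $\ve^2$ times the corner entry of $\HH_\Pi^{-1}$. So the resolvent identity and \eqref{green} give
$$
\jet{D_n-d_1(\cdot+n\om)}_s(\tht)+|t_\Pi|\le\ve^Nr^{-C}\le\delta^2 .
$$
Thus $D_n$ is tame and $\delta/2\le D_n\le1$. We also have $|t_\Pi|\ge(\ve/B)^{|\Pi|+1}$, with $B$ independent of $q$. Finally $|t_\Pi|$ is tame, since $(\log|t_\Pi|)'=-\operatorname{tr}(\HH_\Pi^{-1}\HH_\Pi')$ and $|\Pi|<3/r$.

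Conjugating $J$ by suitable signs $\varsigma_n=\pm1$ replaces each $t_\Pi$ by $|t_\Pi|$. The resulting matrix is $\hat J=D(I-Q)$, where $D$ is diagonal and $Q$ has non-negative entries with row sums at most $1/2$. In particular $\hat J$ and $\HH$ are invertible, and $\hat J^{-1}(n,n')=|\HH^{-1}(n,n')|$ for $n,n'\in S$.

\smallskip
\emph{Step 4 (a bounded solution).} Let $\chi(\tht)=\exp(-1/(1-\tht^2/r^2))$ for $|\tht|<r$, and $\chi=0$ elsewhere. For $|\tht|\le3r$ define
$$
\Psi(\tht)=\sum_n|\HH^{-1}(0,n)|\,\chi(\tht+n\om).
$$
We regard $\chi$ and $\Psi$ also as sequences on $S$, by evaluating them at $\tht+n\om$. Then
\begin{equation}\label{Psi}
\Psi=\hat J^{-1}\chi=\sum_{k\ge0}Q^kD^{-1}\chi .
\end{equation}
The signs $\varsigma_n$ are locally constant in $\tht$, so $\Psi$ is smooth on $(-2r,2r)$. Within $q$ steps the orbit reaches $[-r/2,r/2]$, where $\chi\ge e^{-2}$. Keeping only the corresponding term of \eqref{Psi} for the lower bound, we get
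\begin{equation}\label{Psib}
e^{-2}(\ve/B)^q\le\Psi\le4/\delta .
\end{equation}

Put $\Theta=q^2$, $\bar\chi=\chi+2^{-\Theta}$ and $\bar\Psi=\hat J^{-1}\bar\chi$. By \eqref{Psib}, $2^{-\Theta}/\delta=o(\Psi)$, so $\bar\Psi\le2\Psi$. With $y=1/(1-\tht^2/r^2)$ we have $\chi^{(j)}=O(r^{-j}y^{2j}e^{-y})$. Considering $y\le\Theta$ and $y>\Theta$ separately, we see that $\bar\chi$ is tame.

Each entry of $Q^kD^{-1}\chi$ is a sum of products of $2k+1$ tame factors and one value of $\chi$. Its $j$th derivative is therefore at most $((2k+2)\Gamma)^jQ^kD^{-1}\bar\chi$. The sum of these bounds over $k\le\Theta$ is $O((\Theta\Gamma)^j\bar\Psi)$. The sum over $k>\Theta$ is $O((\Theta\Gamma)^j2^{-\Theta}/\delta)$. Hence $\Psi$ is tame.

Let $w=\chi/\Psi$, a smooth function supported in $[-r,r]$. On this arc
$$
\bar\chi/\Psi\le2\bar\chi/\bar\Psi\le2D_0\le4\delta .
$$
Therefore $\|w\|_{C^s}\le r^{-C}\delta^{-1/2}\cdot\delta$, which tends to $0$ if $\nu$ is large enough.

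By \eqref{Psi}, $(\hat J-w)\Psi=0$. So, for every $\tht$, the sequence $\varsigma_n\Psi(\tht+n\om)$ on $S$ extends to a solution of the eigenvalue equation for the function $\tilde f=t+v_1-w$, at the energy $\la t$. By \eqref{green} and \eqref{Psib} this solution is bounded and does not tend to $0$ at $+\infty$. By (F1), $\gamma(\la t)=0$. \qed

\subsection{Proof of Theorem \ref{T3}}
Write $V=\la f$. The bottom of the spectrum is continuous in $V$, so by (F1) the map $V\mapsto\gamma(\min\sigma(H))$ is upper semicontinuous. By Baire's theorem it suffices to prove the following: for each $V\in C^\infty(\T)$ and $s\ge1$, there are smooth potentials tending to $V$ in $C^s$ for which $\gamma(\min\sigma(H))\to0$.

Since $\beta(\om)=\infty$, there are reduced fractions $p/q$ such that $\eta=\om-p/q$ satisfies $q^{-1}\log(1/|\eta|)\to\infty$. Changing $\om$ to $-\om$ affects neither $\gamma$ nor the spectrum, so we may assume $\eta>0$. Constants $C$ now depend on $V$ and $s$. A function is \emph{moderate} if its $C^{s+1}$ norm is at most $e^{Cq}$.

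\smallskip
\emph{Step 1 (the periodic problem).} Let $E_0(\tht)$ be the bottom of the spectrum for the periodic potential $V(\tht+np/q)$. This function is continuous and $1/q$-periodic, and we may assume that it is minimal at $\tht=0$. Put
$$
W=V-E_0(0)+e^{-q}\sin^2\pi q\tht .
$$
Consider the equation $u_{n+1}+u_{n-1}=W(\tht+np/q)u_n$. Let $M(\tht)$ be the matrix taking $(u_0,u_1)$ to $(u_q,u_{q+1})$, and let $\Delta=\operatorname{tr}M$, a $1/q$-periodic function.

The term added to $V$ is constant along each periodic orbit. By (F4), at distance $x$ below the bottom of the spectrum the trace is at least $2(1+x/C)$. Hence $\Delta(0)=2$ and $\Delta\ge2+C^{-1}e^{-q}\sin^2\pi q\tht$. It follows that
$$
\Delta^2-4=h^2\sin^2\pi q\tht,\qquad\text{with }h\ge e^{-Cq}\text{ smooth, moderate and }1/q\text{-periodic}.
$$
The eigenvalues of $M$ are $\mu_\pm=(\Delta\pm h|\sin\pi q\tht|)/2$. Let $\phi_\pm(\tht)=\log(u_1/u_0)$ for the corresponding positive Floquet solutions. Then
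\begin{equation}\label{ric}
e^{\phi_\pm(\tht)}+e^{-\phi_\pm(\tht-p/q)}=W(\tht),\qquad\frac1q\sum_{n=0}^{q-1}\phi_\pm(\tht+np/q)=\pm L(\tht),
\end{equation}
where $L=q^{-1}\log\mu_+$. In particular $|\phi_\pm|\le C$ and $e^{-Cq}|\sin\pi q\tht|\le L\le C$. We have
$$
e^{\phi_\pm}=\frac{\mu_\pm-M_{11}}{M_{12}},\qquad M_{12}=u_0u_q\sum_{n=0}^{q-1}\frac1{u_nu_{n+1}}\ge e^{-Cq}.
$$
So $\phi_\pm$ are moderate between the points of $\Z/q$. At each of these points $\phi_+$ continues smoothly into $\phi_-$.

\smallskip
\emph{Step 2 (the perturbation).} Choose $x_*\in(0,1/q)$ with $\int_0^{x_*}L=\int_{x_*}^{1/q}L$. Its distance to $\Z/q$ is at least $e^{-Cq}$. Take $\rho=e^{-C'q}\le q^{-2}$ smaller than half this distance, and let $\mathcal Z=[x_*-\rho,x_*+\rho]+\Z/q$. Let $\xi:(0,1/q)\to[0,1]$ be smooth and moderate, equal to $0$ before $x_*-\rho$ and to $1$ after $x_*+\rho$. Extend it $1/q$-periodically. Then
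$$
\phi=(1-\xi)\phi_-+\xi\phi_+
$$
extends to a smooth moderate function on $\T$. Define
$$
\tilde W(\tht)=W(\tht)+e^{-\phi(\tht-\om)}-e^{-\phi(\tht-p/q)} .
$$
Since $\|\tilde W-W\|_{C^s}\le\eta e^{Cq}$, the potentials $\tilde W+E_0(0)$ tend to $V$ in $C^s$. By \eqref{ric} and convexity of the exponential,
\begin{equation}\label{super}
\tilde W(\tht)\ge e^{\phi(\tht)}+e^{-\phi(\tht-\om)},\qquad\text{with equality outside }\mathcal Z .
\end{equation}
Summing the inequalities $2|u_nu_{n+1}|\le e^{\phi(\tht+n\om)}u_n^2+e^{-\phi(\tht+n\om)}u_{n+1}^2$, we see that the operator with potential $\tilde W$ is non-negative. By (F3) it remains to show that $\gamma(0)\to0$ for this potential.

\smallskip
\emph{Step 3 (the exponent).} Modulo $1/q$, an orbit of the rotation by $\om$ advances by $\eta$ at each step. It alternates between passages outside $\mathcal Z$, of length $T\sim1/(q\eta)$, and passages in $\mathcal Z$, of length at most $2\rho/\eta+1=o(T)$. The transfer matrix of a passage of the second kind has norm $e^{o(T)}$.

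Consider a passage of the first kind, starting at $\tht$, and let $S_n=\sum_{j=0}^{n-1}\phi(\tht+j\om)$. Group the terms in blocks of $q$ and use \eqref{ric}. Since $\phi$ is moderate, we get
$$
S_n=\frac1\eta\int_{x_*+\rho}^{x_*+\rho+n\eta}\tilde L(x)\,dx+O(e^{Cq})\qquad(0\le n\le T),
$$
where $\tilde L=L$ for $x<1/q$ and $\tilde L=-L$ for $x>1/q$. The integral first increases and then decreases. By the choice of $x_*$, its final value is $O(\rho)$. Hence $S_n\ge-o(T)$ for all $n\le T$, and $|S_T|=o(T)$.

By \eqref{super}, the sequences
$$
e^{S_n}\qquad\text{and}\qquad e^{S_n}\sum_{j=0}^{n-1}e^{-S_j-S_{j+1}}
$$
solve the equation along the passage, and their Wronskian is $1$. Both are bounded at its beginning and are at most $e^{o(T)}$ at its end. So the transfer matrix of this passage also has norm $e^{o(T)}$. Therefore $\gamma(0)=o(1)$ as $q\to\infty$. \qed

\appendix
\section{}

The following two lemmas control the order of vanishing under multiplication and under a change of scale.

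\begin{lem}\label{A1}
Let $a\ge p+3m+2$ and let $\delta>0$ be small in terms of $m$ and $p$. Let $e_1,\dots,e_p,g,h$ be $C^m$ functions which satisfy, at a given point $\tht$,
$$
\jet{e_i}_m,\ \jet h_m\le1/\delta,\qquad\jet{e_i}_{\mu_i}\ge\delta,\qquad\jet{e_1\cdots e_p-gh}_m\le\delta^a .
$$
If $\mu=\sum\mu_i\le m$, then $\jet g_\mu(\tht)\ge\delta^a$.
\end{lem}

\begin{proof}
Let $Q_i$ be the Taylor polynomial of degree $m$ of $x\mapsto e_i(\tht+\delta^3x)$, and let $\bar Q_i$ be its part of degree at most $\mu_i$. Write $|\cdot|$ for the sum of the moduli of the coefficients. Then
$$
|\bar Q_i|\ge\delta^{3\mu_i+1}/m!,\qquad|Q_i-\bar Q_i|\le m\delta^{3\mu_i+2}.
$$
So $|\prod Q_i-\prod\bar Q_i|=O(\delta)\prod|\bar Q_i|$. By compactness, $|\prod\bar Q_i|\ge c\prod|\bar Q_i|$ with $c=c(m,p)>0$. As $\prod\bar Q_i$ has degree at most $\mu$, some coefficient of $\prod Q_i$ of degree at most $\mu$ has modulus at least $c'\delta^{p+3m}$. Hence $\jet{e_1\cdots e_p}_\mu\ge c'\delta^{p+3m}$, and
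$$
2^m\delta^{-1}\jet g_\mu\ge\jet{gh}_\mu\ge\tfrac12c'\delta^{p+3m}.\qedhere
$$
\end{proof}

\begin{lem}\label{A2}
Let $0\le\nu\le m$, and let $g\in C^m$ satisfy $|g^{(\nu)}|\ge\eta$ on a compact interval $I$.
\begin{enumerate}
\item[(a)] If $\nu\ge1$, there is a set $Y\subset I$ of at most $3m\nu$ points such that $|g(x)|\ge\eta\dist(x,Y)^\nu/\nu!$ on $I$.
\item[(b)] If $x_1,\dots,x_p\in I$ are $\rho$-separated, $\rho\le1$, there are integers $\mu_i\ge0$ with $\sum\mu_i\le\nu$ and $\jet g_{\mu_i}(x_i)\ge c(m)\eta\rho^\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $Y$ consist of the endpoints of $I$ and the zeros of $g,\dots,g^{(\nu-1)}$. By Rolle's theorem it has at most $2+\nu(\nu+1)/2$ points. On each component of $I\setminus Y$, the functions $|g^{(j)}|$, $j<\nu$, are monotone. Integrate $|g^{(j+1)}|$ from $x$ in the direction in which $|g^{(j)}|$ decreases. Downward induction on $j$ gives $|g^{(j)}(x)|\ge\eta\dist(x,Y)^{\nu-j}/(\nu-j)!$.

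(b) Put $c=1/(2^{m+1}m!)$, and let $\mu_i\le\nu$ be the least $j$ with $|g^{(j)}(x_i)|\ge c\eta\rho^\nu$. Suppose $\sum\mu_i>\nu$. Form a divided difference of $g$ with $\nu+1$ nodes, using each $x_i$ at most $\mu_i$ times. It equals $g^{(\nu)}(x)/\nu!$ for some $x\in I$. On the other hand, the recursion for divided differences bounds its modulus by $(2/\rho)^\nu c\eta\rho^\nu<\eta/\nu!$. This is a contradiction.
\end{proof}

\section{}

Here we show that $m$ simple zeros on one orbit can be tuned so as to give a single zero of order $m$. The notation is that of the proof of Theorem \ref{T2}.

\begin{lem}\label{B1}
Let $v$ be a real trigonometric polynomial satisfying \eqref{zeros}, and let $N\ge4|n_1|$. There are $\rho_0,c>0$ and, for large $\la$, real functions $v_\la$ tending to $v$ in $C^\infty$, with the following properties. Let $F$, $F_-$, $F_+$ be the determinants of $\HH_{[-N,N]}$, $\HH_{[-N,-1]}$, $\HH_{[1,N]}$ for the potential $v_\la$. Then $F(\tht)/\tht^m$ and $F_\pm(\tht)$ extend holomorphically to the disc $|\tht|\le\rho_0$ and are bounded there uniformly in $\la$. Moreover
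$$
|F(\tht)/\tht^m|,\ |F_+(\tht)|\ge c\quad(|\tht|\le\rho_0),\qquad|F_-(\tht)|\ge\ve^{mg}\quad(|\tht|\le\ve^{g+1}).
$$
\end{lem}

\begin{proof}
We take $v_\la=v+\sum y_j\chi_j$ with parameters $y_j=o(1)$. Here $\chi_j$ is a smooth function which equals $1$ near $x_j$ and vanishes near the other points $n\om$, $|n|\le N$. All matrix entries are holomorphic in $\tht$, on a small fixed disc, and in the $y_j$. By a \emph{unit} we mean a holomorphic function on this disc whose modulus is bounded above and below uniformly in $\la$. Thus $F_+$ is a unit.

Eliminate the sites of $[-N,N]$ other than $n_1,\dots,n_m$. The Schur complement is a symmetric tridiagonal $m\times m$ matrix. Its $j$th diagonal entry is
$$
v(x_j+\tht)+y_j+O(\ve^2)=(\tht-z_j)e_j(\tht),
$$
where $e_j$ is a unit close to $v'(x_j)$. We use the $z_j$ as parameters in place of the $y_j$. The square of the $j$th off-diagonal entry is $\ve^{2g_j}$ times a unit close to a positive constant.

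Let $Q_j$ be the $j$th leading principal minor divided by $e_1\cdots e_j$. Up to units, $F=Q_m$ and $F_-=Q_{m-1}$. Since the slopes $v'(x_j)$ alternate in sign,
$$
Q_0=1,\qquad Q_1=\tht-z_1,\qquad Q_{j+1}=(\tht-z_{j+1})Q_j+\kappa_jQ_{j-1},
$$
where $\ve^{-2g_j}\kappa_j\to c_j>0$ as $\tht$, the $z_i$ and $\ve$ tend to $0$. The function $Q_j$ depends only on the parameters $z_1,\dots,z_j$. If these are $o(1)$, then $Q_j\to\tht^j$ on the disc. Hence $Q_j=(1+o(1))P_j$, where $P_j$ is the monic polynomial of degree $j$ with the same zeros. Its coefficients are holomorphic in the parameters.

Define scales by
$$
s_0=1,\qquad s_j^{\,j+1}=c_j\ve^{2g_j}s_{j-1}^{\,j-1}\quad(1\le j<m),\qquad s_m=\ve^{g+1}.
$$
For $1\le j<m$ we have $s_j\asymp\ve^{\alpha_j}$, where $\alpha_1=g_1$ and $\alpha_j$ is a weighted mean of $g_j$ and $\alpha_{j-1}$. Since the gaps increase, $\alpha_{j-1}<\alpha_j\le g_j$. So $s_j=o(s_{j-1})$ for $1\le j\le m$.

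\smallskip
\emph{Claim.} Let $1\le j\le m$ and $R>0$, and let $\la$ be large. On the set of monic polynomials $p$ of degree $j$ with all roots in $|\tht|<Rs_j$, there is a holomorphic map $p\mapsto(z_1,\dots,z_j)=o(1)$, real for real $p$, such that
$$
P_j=p,\qquad Q_{j-1}(\tht)=(1+o(1))s_{j-1}^{\,j-1}\quad\text{for }|\tht|\le Rs_j .
$$

For $j=1$ this is clear. Assume it for some $j<m$. Let $\hat p$ be a monic polynomial of degree $j$ near $p_0=1+x+\dots+x^j$, and let $\hat z$ be near $1$. Choose $z_1,\dots,z_j$ by the claim so that $P_j(s_jx)=s_j^{\,j}\hat p(x)$, and put $z_{j+1}=s_j\hat z$. By the recursion and the definition of $s_j$,
$$
s_j^{-j-1}P_{j+1}(s_jx)\to(x-\hat z)\hat p(x)+1\qquad(\la\to\infty),
$$
uniformly for $(\hat p,\hat z)$ in a complex neighbourhood of $(p_0,1)$.

The limit map sends $(p_0,1)$ to $x^{j+1}$. Its differential there is invertible, because $p_0(1)\ne0$. By Cauchy's estimates the convergence holds in $C^1$. So for large $\la$ the map $(\hat p,\hat z)\mapsto s_j^{-j-1}P_{j+1}(s_jx)$ has a holomorphic inverse on a fixed neighbourhood of $x^{j+1}$. By uniqueness, this inverse is real on real polynomials. A polynomial with roots in $|\tht|<Rs_{j+1}$ rescales to $x^{j+1}+o(1)$, so its preimage has $\hat p=p_0+o(1)$. Since $p_0(0)=1$, we get $Q_j=(1+o(1))s_j^{\,j}$ for $|\tht|\le Rs_{j+1}$. This proves the claim.

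Finally, apply the claim with $j=m$ and $p=\tht^m$. Then $F/\tht^m$ is a unit. For $|\tht|\le\ve^{g+1}$ we have $|F_-|\asymp s_{m-1}^{\,m-1}$, which exceeds $\ve^{mg}$ by a factor tending to infinity.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bj05} K. Bjerkl\"ov, \emph{Positive Lyapunov exponent and minimality for a class of one-dimensional quasi-periodic Schr\"odinger equations}, Ergodic Theory Dynam. Systems 25 (2005).
\bibitem{Bj} K. Bjerkl\"ov, \emph{The dynamics of a class of quasi-periodic Schr\"odinger cocycles}, Ann. Henri Poincar\'e 16 (2015); arXiv:1311.5394.
\bibitem{Bj26} K. Bjerkl\"ov, \emph{On the dynamics of quasi-periodic Schr\"odinger cocycles for positive measure sets of frequencies}, J. Spectr. Theory 16 (2026), 1033--1079.
\bibitem{Bo} J. Bourgain, \emph{H\"older regularity of integrated density of states for the almost Mathieu operator in a perturbative regime}, Lett. Math. Phys. 51 (2000).
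\bibitem{CSZ} H. Cao, Y. Shi and Z. Zhang, \emph{Anderson localization and H\"older continuity of the integrated density of states for analytic quasiperiodic Schr\"odinger operators}, arXiv:2603.07180.
\bibitem{C} J. Chan, \emph{Method of variations of potential of quasi-periodic Schr\"odinger equations}, Geom. Funct. Anal. 17 (2008).
\bibitem{DF} D. Damanik and J. Fillman, \emph{One-Dimensional Ergodic Schr\"odinger Operators I}, Amer. Math. Soc., 2022.
\bibitem{E} L. H. Eliasson, \emph{Discrete one-dimensional quasi-periodic Schr\"odinger operators with pure point spectrum}, Acta Math. 179 (1997), 153--196.
\bibitem{FSW} J. Fr\"ohlich, T. Spencer and P. Wittwer, \emph{Localization for a class of one-dimensional quasi-periodic Schr\"odinger operators}, Comm. Math. Phys. 132 (1990).
\bibitem{GS} M. Goldstein and W. Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. 154 (2001).
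\bibitem{HM} R. Han and C. A. Marx, \emph{Large coupling asymptotics for the Lyapunov exponent of quasi-periodic Schr\"odinger operators with analytic potentials}, Ann. Henri Poincar\'e 19 (2018).
\bibitem{H} M. Herman, \emph{Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2}, Comment. Math. Helv. 58 (1983).
\bibitem{JM} S. Jitomirskaya and C. A. Marx, \emph{Dynamics and spectral theory of quasi-periodic Schr\"odinger-type operators}, arXiv:1503.05740.
\bibitem{Kl} S. Klein, \emph{Anderson localization for the discrete one-dimensional quasi-periodic Schr\"odinger operator with potential defined by a Gevrey-class function}, J. Funct. Anal. 218 (2005).
\bibitem{LK} J. Liang and P.-J. Kung, \emph{Uniform positivity of Lyapunov exponent for a class of smooth Schr\"odinger cocycles with weak Liouville frequencies}, Front. Math. China 12 (2017).
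\bibitem{LWY} J. Liang, Y. Wang and J. You, \emph{H\"older continuity of Lyapunov exponent for a family of smooth Schr\"odinger cocycles}, arXiv:1806.03284.
\bibitem{Sin} Ya. G. Sinai, \emph{Anderson localization for one-dimensional difference Schr\"odinger operator with quasiperiodic potential}, J. Statist. Phys. 46 (1987).
\bibitem{SS} E. Sorets and T. Spencer, \emph{Positive Lyapunov exponents for Schr\"odinger operators with quasi-periodic potentials}, Comm. Math. Phys. 142 (1991).
\bibitem{Te} G. Teschl, \emph{Jacobi Operators and Completely Integrable Nonlinear Lattices}, Amer. Math. Soc., 2000.
\bibitem{WY} Y. Wang and J. You, \emph{Quasi-periodic Schr\"odinger cocycles with positive Lyapunov exponent are not open in the smooth topology}, arXiv:1501.05380.
\bibitem{WZ} Y. Wang and Z. Zhang, \emph{Uniform positivity and continuity of Lyapunov exponents for a class of $C^2$ quasiperiodic Schr\"odinger cocycles}, J. Funct. Anal. 268 (2015), 2525--2585.
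\bibitem{XZ} J. Xu and S. Zhang, \emph{Energy discontinuity of the Lyapunov exponent for quasiperiodic Schr\"odinger operators with Gevrey potentials}, arXiv:2610.32623.
\end{thebibliography}

\end{document}
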